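\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Twisted amalgams and $C^*$-simplicity]{Twisted amalgams of profinite groups and $C^*$-simplicity for non-discrete simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22D25, 22D05, 20E06, 20E08, 20E32}

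\begin{document}

\begin{abstract}
A locally compact group is $C^*$-simple if its reduced $C^*$-algebra is simple. The first non-discrete examples were found by Suzuki. We show that a non-discrete $C^*$-simple group can also be compactly generated and simple. We begin with an unfaithful amalgam of five copies of a virtually free pro-$2$ group and twist it by automorphisms of the common subgroup. An explicit twist makes the amalgam faithful and its universal completion $C^*$-simple. A further generic twist, which is trivial on the Frattini quotient, makes the completion abstractly simple. This gives $2^{\aleph_0}$ pairwise non-isomorphic examples, all of which are closed cocompact groups of automorphisms of the $(5,30)$-biregular tree.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a locally compact group with left Haar measure $\mu$, and let $\lambda$ be its left regular representation on $L^2(G)$. For $f\in C_c(G)$ put
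$$\lambda(f)=\int_G f(g)\lambda(g)\,d\mu(g).$$
The norm closure of these operators is the reduced $C^*$-algebra $C^*_r(G)$, and their weak closure is the von Neumann algebra $L(G)$. The group $G$ is \emph{$C^*$-simple} if $C^*_r(G)$ has no closed two-sided ideals other than $0$ and itself. As in \cite{CRW17}, we write $\cS$ for the class of totally disconnected locally compact groups which are non-discrete, compactly generated and topologically simple.

A finite family $\cA=\{P_0,\dots,P_m\}$ of profinite groups with a common open subgroup $B$ is an \emph{amalgam} over $B$. It is \emph{faithful} if the only subgroup of $B$ which is normal in every $P_j$ is the trivial one. Its \emph{universal completion} is the free product of the $P_j$ amalgamated over $B$, topologised so that $B$ is a compact open subgroup.

This paper answers the question whether a group in $\cS$ can be $C^*$-simple. The examples come from the two constructions below. Homomorphisms of topological groups are always continuous, bases of free pro-$2$ groups converge to $1$, and $\Phi$ denotes the Frattini subgroup.

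\begin{construction}\label{con:1}
Let $F$ be a free profinite group of countably infinite rank and let $M$ be an open normal subgroup with $F/M\cong A_5$. Put $P=F/M_0$, where $M/M_0$ is the maximal pro-$2$ quotient of $M$. Let $W\leqslant P$ be the preimage of a Sylow $2$-subgroup of $A_5$, and let $B,B'<W$ be the preimages of two distinct subgroups of order two. Then $|P:B|=30$, the subgroups $B$ and $B'$ are conjugate in $P$, and $P$ is the normal closure of $B$.

The group $W$ is the maximal pro-$2$ quotient of an open subgroup of $F$, so it is free pro-$2$ of countably infinite rank. Choose a basis $c,x_1,x_2,\dots$ of $W$ with all $x_i\in B$, and put $x_0=c^2$ and $x_{-i}=cx_ic^{-1}$ for $i\geqslant1$. Then $(x_i)_{i\in\ZZ}$ is a basis of $B$.
\end{construction}

\begin{construction}\label{con:2}
Let $\beta=(\beta_1,\dots,\beta_4)\in\Aut(B)^4$. Put $P_0=P$. For $1\leqslant j\leqslant4$ take a copy $P_j$ of $P$, and identify each $b\in B$ with the copy of $\beta_j^{-1}(b)$ in $P_j$. This gives an amalgam $\cA_\beta=\{P_0,\dots,P_4\}$ over $B$. We denote its universal completion by $G_\beta$.

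For $\pi\in\Sym(\ZZ)$ define four automorphisms of $B$ as follows, where basis elements which are not mentioned are fixed:
$$\alpha_1:x_i\mapsto x_{i+1}\ (i\in\ZZ),\quad \alpha_2:x_0\leftrightarrow x_1,\quad \alpha_3:x_1\mapsto x_1x_2,\quad \alpha_4:x_i\mapsto x_{\pi(i)}\ (i\in\ZZ).$$
With the topology of uniform convergence, $\Aut(B)$ is a Polish group. Let $\IA(B)$ be the closed normal subgroup of automorphisms which are trivial on $B/\Phi(B)$, and put
$$X_\pi=\alpha_1\IA(B)\times\dots\times\alpha_4\IA(B).$$
\end{construction}

In 1975 Powers \cite{Pow} proved that the free group of rank two is $C^*$-simple. For discrete groups the property is now well understood: by work of Kalantar and Kennedy \cite{KK} and of Breuillard, Kalantar, Kennedy and Ozawa \cite{BKKO}, it is equivalent to freeness of the action on the Furstenberg boundary.

De la Harpe \cite{dlH} asked whether a non-discrete group can be $C^*$-simple. Raum \cite{Raum} showed that such a group is totally disconnected, and in 2017 Suzuki \cite{Suz17} published the first examples. Later examples include completions of Baumslag--Solitar groups and their generalisations \cite{Raum,Muk}, and the non-elementary groups of \cite{Suz22}. The subject is among those in the problem list of Caprace and Monod \cite{CM}.

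The classical members of $\cS$, such as the simple algebraic groups over non-archimedean local fields, are of type I and are far from being $C^*$-simple. Attention has therefore turned to the Neretin groups. In 2022 Caprace, Le Boudec and Matte Bon \cite{CLM} proved that these act freely on their Furstenberg boundaries. In 2025 Morando \cite{Mor} proved that their von Neumann algebras are factors. These are the closest earlier results that we know of. Neither gives $C^*$-simplicity, and to our knowledge no group in $\cS$ has previously been shown to have this property. We prove the following.

\begin{theorem}\label{thm:main}
Let $\pi\in\Sym(\ZZ)$ and let $T$ be the biregular tree with valencies $5$ and $30$.
\begin{itemize}
\item[(1)] For every $\beta\in X_\pi$ the amalgam $\cA_\beta$ is faithful, and $G_\beta$ is a non-discrete closed subgroup of $\Aut(T)$ acting cocompactly on $T$.
\item[(2)] For every $\beta\in X_\pi$ the group $G_\beta$ is $C^*$-simple. Moreover, $C^*_r(G_\beta)$ has a unique nonzero densely defined lower semicontinuous trace up to scaling, and $L(G_\beta)$ is a factor of type $\mathrm{II}_\infty$.
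\item[(3)] For every $\beta$ in a dense $G_\delta$ subset of $X_\pi$, the group $G_\beta$ is abstractly simple.
\item[(4)] As $\pi$ varies, the groups in $(3)$ give $2^{\aleph_0}$ isomorphism classes of $C^*$-simple groups in $\cS$.
\end{itemize}
\end{theorem}

The method comes from a paper of Giudici, Ivanov, Morgan and Praeger \cite{GIMP}, which builds on Goldschmidt's description of the amalgams of a given type \cite{Gol}. Those authors start with an unfaithful amalgam in $\mathrm{AGL}_4(2)$ and twist it by two automorphisms of the common subgroup. One moves the shared normal subgroup and makes the amalgam faithful. The other preserves faithfulness but changes the completions, from $A_{16}$ to $M_{24}$ and $He$. Our untwisted amalgam is also unfaithful, since $M/M_0$ is normal in all its members. The $\alpha_j$ play the first of the two roles and $\IA(B)$ plays the second.

Several other ideas are borrowed. Automorphisms of open subgroups of free pro-$p$ groups were used to construct simple groups in \cite{BELRVW}. The category argument of Section~\ref{sec:simple} is modelled on the generic freeness arguments of Dixon \cite{Dix} and Ab\'ert \cite{Abe}. Part (2) follows from a general criterion, Theorem~\ref{thm:criterion}, which applies the averaging method of Powers in corners of $C^*_r(G)$, as in \cite{Raum,Muk}. Uncountable families in $\cS$ were first found by Smith \cite{Smi}; see also \cite{Cas}. Our criterion is only a sufficient condition, and it does not decide whether the Neretin groups are $C^*$-simple.

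\section{The Frattini quotient and the coset tree}

We recall some facts about a free pro-$2$ group $U$ of countably infinite rank; see \cite[Chapter 3]{RZ} and \cite[Chapter 7]{Koch}. Let $Z$ be an open normal subgroup with $U/Z$ cyclic of order $2^k$. Then $U$ has a basis $y_0,y_1,\dots$ with $y_i\in Z$ for $i\geqslant1$, and $Z$ is free on the Schreier basis
\begin{equation}\label{eq:schreier}
y_0^{2^k},\qquad y_0^{a}y_iy_0^{-a}\quad(i\geqslant1,\ 0\leqslant a<2^k).
\end{equation}

Put $H^1(U)=\Hom(U,\FF_2)$. Any basis $(y_i)$ of $U$ gives a dual basis $(y_i^*)$ of this vector space. The Magnus embedding $y_i\mapsto1+Y_i$ identifies $\FF_2[[U]]$ with the algebra of power series in non-commuting variables $Y_i$. The Zassenhaus subgroup $D_n(U)$ consists of those $u$ for which $u-1$ has no terms of degree less than $n$. For $u\in D_n(U)$, let $\la u\ra_U$ be the $n$-linear form on $H^1(U)$ whose value at $(y^*_{i_1},\dots,y^*_{i_n})$ is the coefficient of $Y_{i_1}\cdots Y_{i_n}$ in $u$. These objects do not depend on the basis, and they have the following standard properties.
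\begin{itemize}
\item[(Z1)] $D_1(U)=U$, $D_2(U)=\Phi(U)$ and $\bigcap_nD_n(U)=1$. The group $D_n(U)/D_{n+1}(U)$ is central in $U/D_{n+1}(U)$.
\item[(Z2)] The map $u\mapsto\la u\ra_U$ is a continuous homomorphism from $D_n(U)$ to the compact group of all $n$-linear forms on $H^1(U)$. Its kernel is $D_{n+1}(U)$.
\item[(Z3)] A homomorphism $f:U\to U'$ of free pro-$2$ groups maps $D_n(U)$ into $D_n(U')$, and
$$\la f(u)\ra_{U'}(\varphi_1,\dots,\varphi_n)=\la u\ra_U(\varphi_1\circ f,\dots,\varphi_n\circ f).$$
\end{itemize}
We abbreviate $D_n(B)$ to $D_n$.

\begin{lemma}\label{lem:IA}
Let $\delta$ be an endomorphism of $B$ which induces the identity on $B/\Phi(B)$. Then $\delta\in\IA(B)$, and every open subgroup of $B$ is invariant under a positive power of $\delta$.
\end{lemma}
\begin{proof}
The map $\delta$ is onto modulo $\Phi(B)$, so it is onto. By (Z2) and (Z3) it is trivial on each $D_n/D_{n+1}$, so it is injective by (Z1). Since $D_n/D_{n+1}$ has exponent two, the square of an automorphism which is trivial on $B/D_n$ and on $D_n/D_{n+1}$ is trivial on $B/D_{n+1}$. Hence $\delta^{2^n}$ is trivial on $B/D_n$. By compactness, every open subgroup contains some $D_n$.
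\end{proof}

The coset graph of $\cA_\beta$ has as vertices the left cosets of $B,P_0,\dots,P_4$ in $G_\beta$, with $gB$ joined to each $gP_j$. It is a tree \cite[Chapter I]{Ser}, and we identify it with $T$. We write $\partial T$ for its space of ends. The next lemma lists the properties of $G_\beta$ that we shall use.

\begin{lemma}\label{lem:A}
Let $\beta\in X_\pi$ and $G=G_\beta$.
\begin{itemize}
\item[(A1)] $G$ is second countable, compactly generated and unimodular. It acts properly and cocompactly on $T$, and each of its orbits on $\partial T$ is dense.
\item[(A2)] $G$ is the normal closure of $B$.
\item[(A3)] Every injective linear map from a finite-dimensional subspace of $H^1(B)$ to $H^1(B)$ is induced by an element of $N_G(B)$.
\item[(A4)] Some $g\in N_G(B)$ conjugates $x_i$ to $x_{i+2}$ modulo $\Phi(B)$ for all $i$.
\item[(A5)] Some $z\in N_G(B)$ is hyperbolic on $T$ and acts trivially on $B/\Phi(B)$.
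\end{itemize}
\end{lemma}
\begin{proof}
The group $G$ is generated by the compact open subgroups $P_j$, and $B$ has countable index. The stabiliser of a vertex of valency $30$ is transitive on its neighbours. By choosing such a vertex inside a given half-tree, we can move any end into that half-tree. This gives (A1). Each $P_j$ is the normal closure of $B$ in $P_j$, which gives (A2).

On $B/\Phi(B)=\FF_2^{\ZZ}$ the element $c$ acts as the coordinate permutation $\rho:i\mapsto-i$. Its copy $c_j\in P_j$ normalises $B$ and acts as $\alpha_j\rho\alpha_j^{-1}$. Write $\tau_{a,b}$ for the transvection of $B/\Phi(B)$ induced by $x_a\mapsto x_ax_b$. Then $c_1c$, $c_2c$ and $c_3c$ act respectively as
$$i\mapsto i+2,\qquad \text{a $3$-cycle on }\{-1,0,1\},\qquad \tau_{1,2}\,\tau_{-1,-2}.$$
Thus (A4) holds with $g=c_1c$. The fixed subtrees of $c$ and $c_2$ are separated by the vertex $B$, so $c_2c$ is hyperbolic. Thus (A5) holds with $z=(c_2c)^3$.

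The $3$-cycles on the sets $\{2k-1,2k,2k+1\}$ generate the finitary alternating group on $\ZZ$, so $N_G(B)$ induces all of this group. By conjugation it induces $\tau_{a,b}\tau_{k,l}$ for any four distinct indices. For seven distinct indices we have
$$[\tau_{a,b}\tau_{k,l},\ \tau_{b,d}\tau_{m,n}]=\tau_{a,d}.$$
Hence $N_G(B)$ induces every elementary transvection of $H^1(B)$ with respect to $(x_i^*)$. It therefore induces the full linear group on the span of any finite set of the $x_i^*$, and (A3) follows.
\end{proof}

\section{Determining the normal subgroups which meet $B$}\label{sec:normal}

In this section we work under the following hypothesis:
\begin{center}
$\beta\in X_\pi$, and $N$ is a normal subgroup of $G=G_\beta$ with $N\cap B\neq1$.
\end{center}
The subgroup $N$ is not assumed to be closed. We shall show that $N=G$.

\begin{lemma}\label{lem:depth}
$N\cap B$ is not contained in $\Phi(B)$.
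\end{lemma}
\begin{proof}
Let $n$ be maximal with $N\cap B\leqslant D_n(B)$, and suppose that $n\geqslant2$. As $B'$ is conjugate to $B$, we have $N\cap B'\leqslant D_n(B')$. Also $N\cap B\leqslant\Phi(B)\leqslant\Phi(W)\leqslant B'$, and so $N\cap B\leqslant D_n(B')$.

Let $\psi\in H^1(W)$ have kernel $B'$. Let $u\in N\cap B$ and $\psi_2,\dots,\psi_n\in H^1(W)$. Applying (Z3) to the inclusions of $B$ and $B'$ in $W$ gives
\begin{equation}\label{eq:vanish}
\la u\ra_B(\psi|_B,\psi_2|_B,\dots,\psi_n|_B)=\la u\ra_W(\psi,\psi_2,\dots,\psi_n)=\la u\ra_{B'}(0,\psi_2|_{B'},\dots,\psi_n|_{B'})=0.
\end{equation}

By the choice of $n$ and (Z2), there are $u\in N\cap B$ and $\varphi_1,\dots,\varphi_n\in H^1(B)$ with $\la u\ra_B(\varphi_1,\dots,\varphi_n)\neq0$. In particular $\varphi_1\neq0$. Also $\psi|_B\neq0$, since $B\neq B'$. The restriction map $H^1(W)\to H^1(B)$ has kernel of order two, so its image $E$ is infinite-dimensional. By (A3), some element of $N_G(B)$ induces an automorphism $h$ of $B$ with $\varphi_1\circ h^{-1}=\psi|_B$ and $\varphi_i\circ h^{-1}\in E$ for all $i$. By (Z3), the element $h(u)$ of $N\cap B$ violates (\ref{eq:vanish}).
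\end{proof}

\begin{lemma}\label{lem:dense}
$N$ is dense in $G$.
\end{lemma}
\begin{proof}
The annihilator of $N\cap B$ in $H^1(B)$ is invariant under $N_G(B)$, and it is a proper subspace by Lemma~\ref{lem:depth}. By (A3) it is zero. Hence $N\cap B$ is dense in $B$, and the claim follows from (A2).
\end{proof}

To pass from $\overline N$ to $N$ we use contraction, as Caprace, Reid and Willis do in \cite{CRW14}.

\begin{lemma}\label{lem:lang}
Suppose that $\sigma\in\Aut(B)$ maps $x_i$ to $x_{i+2}$ modulo $\Phi(B)$ for all $i$. Then every element of $B$ has the form $u^{-1}\sigma(u)$ with $u\in B$.
\end{lemma}
\begin{proof}
Write $L_n=D_n/D_{n+1}$ additively. By (Z2) we may regard it as a closed group of $n$-linear forms. Suppose that $u\in D_n$ lies in the closed subgroup generated by finitely many of the $x_i$. Its image $\bar u\in L_n$ is nonzero on only finitely many tuples of the $x_i^*$, so $\sigma^k\bar u\to0$ by (Z3). Thus $\sum_{k\geqslant0}\sigma^k\bar u$ converges in $L_n$, and $1-\sigma$ maps this sum to $\bar u$.

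Every element of $D_n$ is a limit of such elements $u$, namely its images under the retractions which kill the $x_i$ with $|i|>m$. The image of $1-\sigma$ on $L_n$ is closed, so it is all of $L_n$.

Now let $b\in B$ and suppose that $b\equiv u^{-1}\sigma(u)$ modulo $D_n$. By the above there is $v\in D_n$ with $b\equiv u^{-1}\sigma(u)v^{-1}\sigma(v)$ modulo $D_{n+1}$. Since $L_n$ is central, $b\equiv(uv)^{-1}\sigma(uv)$ modulo $D_{n+1}$. Induction on $n$ and compactness finish the proof.
\end{proof}

\begin{proposition}\label{prn:normal}
We have $N=G$. In particular, part $(1)$ of Theorem~\ref{thm:main} holds.
\end{proposition}
\begin{proof}
Let $g$ be as in (A4). By Lemma~\ref{lem:dense} there is $h\in N\cap gB$. By Lemma~\ref{lem:lang} each element of $B$ has the form $u^{-1}huh^{-1}$, and so lies in $N$. Hence $N=G$ by (A2).

It follows that $B$ contains no nontrivial normal subgroup of $G$. Thus $\cA_\beta$ is faithful, and so is the action on $T$. This action is proper and cocompact by (A1), and $G$ is non-discrete since $B$ is infinite.
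\end{proof}

\section{Determination of simple completions}\label{sec:simple}

It remains to exclude normal subgroups which meet $B$ trivially. For this we use the abstract commensurator $\Comm(B)$. Its elements are the isomorphisms between open subgroups of $B$, where two are identified if they agree on an open subgroup. No nontrivial element of $B$ centralises an open subgroup, and this has the following consequences \cite[Sections 2 and 3]{BEW}.
\begin{itemize}
\item[(C1)] Two representatives of an element of $\Comm(B)$ which have the same domain are equal. Thus $\Aut(B)$ embeds in $\Comm(B)$, and so does $B$ by conjugation.
\item[(C2)] $\Comm(B)$ is a topological group with $B$ as an open subgroup, and only its identity element centralises an open subgroup.
\item[(C3)] Conjugation defines a homomorphism $\theta:G_\beta\to\Comm(B)$. Its kernel consists of the elements which centralise an open subgroup.
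\end{itemize}

The normal subgroup $P\cap\ker\theta$ of $P$ meets the Sylow $2$-subgroup $W$ trivially. It is therefore isomorphic to a normal subgroup of $A_5$ of odd order, and so it is trivial. We identify $P$ with $\theta(P)$. Then $\theta$ maps the copy in $P_j$ of an element $y\in P$ to $\beta_jy\beta_j^{-1}$.

We shall prove that $\theta$ is injective for generic $\beta$. To detect nontrivial elements we use the vector space
$$\cM=\varinjlim\Hom(U,\QQ_2),$$
where $U$ runs over the open subgroups of $B$. The restriction maps in this limit are injective. The group $\Comm(B)$ acts linearly on $\cM$ by $(a\chi)(u)=\chi(a^{-1}ua)$. Each $U$ fixes $\Hom(U,\QQ_2)$ pointwise, so $C\chi$ is finite whenever $\chi\in\cM$ and $C\subseteq\Comm(B)$ is compact.

\begin{lemma}\label{lem:scalar}
\begin{itemize}
\item[(1)] Let $Z\trianglelefteq U$ be open subgroups of $B$ with $U/Z$ cyclic. Then some $\chi\in\Hom(Z,\QQ_2)$ generates a regular $\QQ_2[U/Z]$-module.
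\item[(2)] No nontrivial element of $\Comm(B)$ acts on $\cM$ as a scalar.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $\chi$ send $y_1$ to $1$ and the other members of the basis (\ref{eq:schreier}) to $0$. For $0\leqslant a,b<2^k$, the value of $y_0^a\chi$ on $y_0^by_1y_0^{-b}$ is $1$ if $a=b$ and $0$ otherwise. So the translates of $\chi$ are linearly independent.

(2) Given $1\neq u\in B$, choose an open normal subgroup $Z$ with $u\notin Z$ and apply (1) to $U=\la u\ra Z$. This shows that $B$ acts faithfully on $\cM$. Suppose that $a$ acts as a scalar. For $u\in B\cap a^{-1}Ba$, the element $aua^{-1}u^{-1}$ of $B$ acts trivially, so it equals $1$. Hence $a=1$ by (C2).
\end{proof}

\begin{lemma}\label{lem:independent}
Let $C$ be a compact subset of $\Comm(B)$ with $1\notin C$. Then some $\chi\in\cM$ lies outside the linear span of $C\chi$.
\end{lemma}
\begin{proof}
We may assume that $C$ is nonempty. For each $a\in C$, Lemma~\ref{lem:scalar}(2) provides a vector which is not an eigenvector of $a$. The same vector works for all elements near $a$. By compactness there is a finite-dimensional subspace $E$ of $\cM$ which contains such a vector for every $a\in C$.

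Choose $U$ with $E\leqslant\Hom(U,\QQ_2)$, and $a_1,\dots,a_l\in C$ with $C\subseteq\bigcup_ja_jU$. The eigenvectors of $a_j$ in $E$ lie in finitely many proper subspaces of $E$. Hence there is $\psi\in E$ with $a_j\psi\notin\QQ_2\psi$ for all $j$. We scale it so that $\psi(U)=\ZZ_2$.

Put $U_1=U\cap\bigcap_ja_jUa_j^{-1}$, and let $R_j$ be the kernel of $a_j\psi$ on $U_1$. As $\psi$ and $a_j\psi$ are not proportional, there is $u_j\in R_j$ with $\psi(u_j)\neq0$. Let $\cM_j$ be the space of vectors fixed by $R_j$. It is killed by $u_j-1$, and it is $U_1$-invariant because $R_j\trianglelefteq U_1$. Therefore
$$\Pi=(u_1-1)(u_2-1)\cdots(u_l-1)$$
kills every $\cM_j$.

Choose $k$ so that no $u_j$ lies in $Z=\psi^{-1}(2^k\ZZ_2)$, and let $\chi$ be given by Lemma~\ref{lem:scalar}(1). The image of $\Pi$ in $\QQ_2[U/Z]$ is nonzero, as one sees by applying a faithful character of the cyclic group $U/Z$. Thus $\Pi\chi\neq0$. On the other hand, for $u\in U$ the vector $u\chi$ is fixed by $\ker\psi$, which contains $a_j^{-1}R_ja_j$. Hence $a_ju\chi\in\cM_j$, and so $\Pi$ kills $C\chi$.
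\end{proof}

\begin{lemma}\label{lem:perturb}
Let $b_1,\dots,b_l\in\Comm(B)\setminus B$, where $l\geqslant0$. Let $e_1,\dots,e_l\in\{\pm1\}$, and let $Q\subseteq\Comm(B)$ be compact. Then there are elements $\delta\in\IA(B)$, arbitrarily close to $1$ in the topology of uniform convergence, such that
\begin{equation}\label{eq:product}
\delta\,(b_1\delta^{e_1}b_1^{-1})\cdots(b_l\delta^{e_l}b_l^{-1})\notin Q.
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:independent} to $C=\bigcup_iBb_i^{-1}$ to obtain $\chi$. The set $C\chi$ is finite and $B$-invariant. Let $Z$ be an open normal subgroup of $B$ on which $\chi$ and all members of $C\chi$ are defined. Let $R\leqslant Z$ be the common kernel of the members of $C\chi$. Then $R\trianglelefteq B$. Since $\chi$ is not in the span of $C\chi$, there is $v\in R$ with $\chi(v)\neq0$.

The basis of $B$ converges to $1$, so some $x_m$ lies in $Z$. For $\nu\in2\ZZ_2$, the endomorphism which sends $x_m$ to $x_mv^\nu$ and fixes the other basis elements lies in $\IA(B)$ by Lemma~\ref{lem:IA}. Let $\delta_\nu$ be its inverse. Then $\delta_\nu\to1$ as $\nu\to0$.

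Since $\delta_\nu$ is trivial on $B/R$, it fixes each $b_i^{-1}\chi$. So for $\delta=\delta_\nu$, the product in (\ref{eq:product}) maps $\chi$ to $\delta_\nu\chi$. These vectors are pairwise distinct, because
$$(\delta_\nu\chi)(x_m)=\chi(x_m)+\nu\chi(v).$$
As $Q\chi$ is finite, (\ref{eq:product}) holds for all but finitely many $\nu$.
\end{proof}

A \emph{word of length} $n\geqslant1$ is an expression
$$w=a_0t_{j_1}^{e_1}a_1\cdots t_{j_n}^{e_n}a_n$$
in variables $t_1,\dots,t_4$, with $a_i\in\Comm(B)$ and $e_i=\pm1$. It is \emph{reduced} if $a_i\notin B$ whenever $0<i<n$, $j_i=j_{i+1}$ and $e_i=-e_{i+1}$. Substituting $\beta_j$ for $t_j$ gives an element $w(\beta)\in\Comm(B)$.

\begin{proposition}\label{prn:generic}
For every reduced word $w$, the set $X(w)=\{\beta\in X_\pi\mid w(\beta)\in B\}$ is closed and nowhere dense in $X_\pi$.
\end{proposition}
\begin{proof}
Suppose that $\beta^{(k)}\to\beta$ and $w(\beta^{(k)})=b_k\in B$. We may assume that $b_k\to b$. Fix representatives of the $a_i$, and an open subgroup $U$ on which the composite map $w(\beta)$ is defined. The image of a given open subgroup under an automorphism of $B$ is a locally constant function of the automorphism. So for large $k$ the composite $w(\beta^{(k)})$ is also defined on $U$, and it converges there to $w(\beta)$. By (C1) it is conjugation by $b_k$ on all of $U$. Hence $w(\beta)=b$, and $X(w)$ is closed.

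We show by induction on $n$ that $X(w)$ has empty interior. Let $\beta$ be an interior point, and put $j=j_1$ and $s=\beta_j^{e_1}$. For $\delta\in\IA(B)$, define $\beta'\in X_\pi$ by changing the $j$th coordinate so that $s$ becomes $\delta s$. Then
\begin{equation}\label{eq:change}
w(\beta')=a_0\,\delta\prod_{i>1,\ j_i=j}\bigl(b_i\delta^{e_1e_i}b_i^{-1}\bigr)\,a_0^{-1}\,w(\beta),
\end{equation}
where the product is taken in increasing order of $i$, and
$$b_i=\begin{cases}sh_i&\text{if }e_i=e_1,\\ sh_is^{-1}&\text{if }e_i=-e_1,\end{cases}\qquad h_i=a_1\beta_{j_2}^{e_2}a_2\cdots\beta_{j_{i-1}}^{e_{i-1}}a_{i-1}.$$
In the first case $b_i$ is the value of a reduced word of length $i-1<n$. In the second case $b_i\in B$ if and only if $h_i\in B$. Here either $i>2$ and $h_i$ is the value of a reduced word of length $i-2$, or $i=2$ and $h_i=a_1\notin B$.

By induction we may therefore choose the interior point $\beta$ so that no $b_i$ lies in $B$. (When $n=1$ there are no $b_i$.) Apply Lemma~\ref{lem:perturb} with $Q=a_0^{-1}Ba_0$. By (\ref{eq:change}) we obtain points $\beta'\notin X(w)$ arbitrarily close to $\beta$, a contradiction.
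\end{proof}

\begin{theorem}\label{thm:simple}
For every $\beta$ in a dense $G_\delta$ subset of $X_\pi$, the group $G_\beta$ is abstractly simple. As $\pi$ varies, these groups fall into $2^{\aleph_0}$ isomorphism classes of topological groups.
\end{theorem}
\begin{proof}
Fix a left transversal of $B$ in $P$, and use its copies in the $P_j$. Each element of $G_\beta\setminus P$ has a normal form $y_1\cdots y_kb$. Here $b\in B$, the $y_i$ are transversal elements outside $B$, consecutive $y_i$ come from different members, and some $y_i$ lies outside $P_0$. Then $\theta(y_1\cdots y_k)=w(\beta)$ for a reduced word $w$, taken from a countable list which does not depend on $\beta$. By Proposition~\ref{prn:generic} and Baire's theorem, the points $\beta$ outside all the corresponding sets $X(w)$ form a dense $G_\delta$ set. For these $\beta$ the map $\theta$ is injective.

Fix such a $\beta$, and let $N$ be a proper normal subgroup of $G_\beta$. By Proposition~\ref{prn:normal} we have $N\cap B=1$. If $g\in N$ and $u\in B\cap g^{-1}Bg$, then $gug^{-1}u^{-1}\in N\cap B=1$. So $g\in\ker\theta=1$ by (C3). Thus $G_\beta$ is simple.

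Let $\Gamma_\pi\leqslant\Sym(\ZZ)$ be generated by the permutations which $c,c_1,c_2,c_4$ induce on the coordinates of $B/\Phi(B)$. The first three do not depend on $\pi$, and they generate a group containing the finitary alternating group. The relations among the four generators determine how the fourth acts on that group by conjugation, so they determine $\pi\rho\pi^{-1}$. There are $2^{\aleph_0}$ possibilities for this involution, and a countable group has only countably many generating quadruples. Hence the $\Gamma_\pi$ have $2^{\aleph_0}$ isomorphism types.

A given group $G=G_\beta$ has countably many compact open subgroups $U$. For each of them, $N_G(U)$ induces a countable group on $\Hom(U,\FF_2)$. Only countably many of the types $\Gamma_\pi$ embed in one of these groups, and the second assertion follows.
\end{proof}

\section{The reduced $C^*$-algebras of the completions}

Part (2) of Theorem~\ref{thm:main} is a special case of the following result.

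\begin{theorem}\label{thm:criterion}
Let $T$ be a locally finite tree with all valencies at least three. Let $G$ be a closed subgroup of $\Aut(T)$ whose orbits on $\partial T$ are all dense. Suppose that $G$ contains a hyperbolic element $z$ and a compact open subgroup $V$ such that every open subgroup of $V$ is normalised by a positive power of $z$. Then $G$ is $C^*$-simple.

If $G$ is also unimodular and non-discrete, then $C^*_r(G)$ has a unique nonzero densely defined lower semicontinuous trace up to scaling, and $L(G)$ is a factor of type $\mathrm{II}_\infty$.
\end{theorem}

Call a compact open subgroup $K$ of $G$ \emph{good} if the following holds. For every compact set $C\subseteq G\setminus K$ and every $n\geqslant1$, there are $h_1,\dots,h_n\in N_G(K)$ and pairwise disjoint clopen sets $E_1,\dots,E_n\subseteq\partial T$ such that
\begin{equation}\label{eq:good}
h_igh_i^{-1}(\partial T\setminus E_i)\subseteq E_i\qquad(g\in C,\ 1\leqslant i\leqslant n).
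\end{equation}

\begin{lemma}\label{lem:good}
Under the hypotheses of Theorem~\ref{thm:criterion}, every neighbourhood of $1$ in $G$ contains a good subgroup.
\end{lemma}
\begin{proof}
After shrinking $V$ we may assume that it fixes a vertex. Let $S$ be a finite ball in $T$. We shall find a good subgroup which fixes $S$ pointwise.

The orbits of $G$ on $\partial T$ are infinite and dense. So we can choose conjugates $z_i=g_izg_i^{-1}$, $1\leqslant i\leqslant m$, such that $z_1$ and $z_2$ have no common fixed end, and each component of $T\setminus S$ contains the attracting end of some $z_i$. Put $K_0=\bigcap_ig_iVg_i^{-1}$. By hypothesis there is $k\geqslant1$ such that $\Lambda=\la z_1^k,\dots,z_m^k\ra$ normalises $K_0$. By the choice of $z_1$ and $z_2$, all orbits of $\Lambda$ on $\partial T$ are infinite.

Let $Y$ be the smallest $\Lambda$-invariant subtree, which is the union of the axes of the hyperbolic elements of $\Lambda$. It contains $S$. Let $K$ be the pointwise stabiliser of $Y$ in $G$. The fixed subtree of $K_0$ is nonempty and $\Lambda$-invariant, so it contains $Y$. Hence $K_0\leqslant K$, and $K$ is a compact open subgroup normalised by $\Lambda$.

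Let $Y'$ be a half-tree of $Y$. Its bounding edge lies on an axis, so there is a hyperbolic $h\in\Lambda$ with
\begin{equation}\label{eq:half}
hY'\subseteq Y'\qquad\text{and}\qquad\bigcup_{r\geqslant0}h^{-r}Y'=Y.
\end{equation}
In particular $Y'$ has infinitely many ends, and the attracting ends of the hyperbolic elements of $\Lambda$ are dense in $\partial Y$.

We claim that an element $g\in G$ which fixes a nonempty open subset of $\partial Y$ pointwise lies in $K$. Such an element fixes all the ends of some half-tree of $Y$. It fixes the median of three of these ends, and hence all the rays from that vertex to these ends. So $g$ lies in the pointwise stabiliser $L$ of a smaller half-tree $Y'$ of $Y$. With $h$ as in (\ref{eq:half}) we have $K\leqslant L\leqslant hLh^{-1}$. Since $h$ normalises $K$, the finite indices $|L:K|$ and $|hLh^{-1}:K|$ are equal, so $h$ normalises $L$. Thus $L$ fixes every $h^{-r}Y'$ pointwise, and $L=K$. This proves the claim.

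Now let $C\subseteq G\setminus K$ be compact, and choose $a_1,\dots,a_l\notin K$ with $C\subseteq\bigcup_ja_jK$. By the claim, the fixed set of each $a_j$ in $\partial Y$ is closed and nowhere dense. So there is a hyperbolic $h\in\Lambda$ whose attracting end $\xi$ is moved by every $a_j$. Cut $T$ at an edge on the axis of $h$, and let $\Omega\subseteq\partial T$ be the set of ends on the side of $\xi$. Then $K\Omega=\Omega$. If the edge is far enough towards $\xi$, then $a_j\Omega\cap\Omega=\emptyset$ for all $j$. Hence $g\Omega\cap\Omega=\emptyset$ for all $g\in C$.

As $r\to\infty$, the sets $h^{-r}(\partial T\setminus\Omega)$ shrink to the repelling end $\eta$ of $h$. Choose $f_1,\dots,f_n\in\Lambda$ with the ends $f_i\eta$ distinct. Put $h_i=f_ih^{-r}$ and $E_i=h_i(\partial T\setminus\Omega)$. Then (\ref{eq:good}) holds, and the $E_i$ are pairwise disjoint for large $r$.
\end{proof}

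For a compact open subgroup $K$, let $p_K=\lambda(1_K)/\mu(K)$. This is the projection onto the left $K$-invariant functions in $L^2(G)$. Put
$$A_K=p_KC^*_r(G)p_K\qquad\text{and}\qquad\omega_K(x)=\la x1_K,1_K\ra/\mu(K).$$
The right translates of $1_K$ span a dense subspace of $p_KL^2(G)$, and right translations commute with $L(G)$. So $\omega_K$ is a faithful normal state on $p_KL(G)p_K$.

\begin{lemma}\label{lem:powers}
Let $K$ be good and $x\in A_K$. Then $\omega_K(x)p_K$ lies in the norm-closed convex hull of $\{\lambda(h)x\lambda(h)^*\mid h\in N_G(K)\}$.
\end{lemma}
\begin{proof}
By approximation we may assume that $x=\lambda(f)$, where $f\in C_c(G)$ is $K$-bi-invariant. Then $x=\omega_K(x)p_K+y$, where $y=\lambda(f1_{G\setminus K})$. The support $C$ of $f1_{G\setminus K}$ is compact and misses $K$. Take $h_i$ and $E_i$ as in (\ref{eq:good}), and put $y_i=\lambda(h_i)y\lambda(h_i)^*$.

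Fix $\zeta\in\partial T$, and let $q_i$ be the projection of $L^2(G)$ onto the functions supported on $\{g\mid g\zeta\in E_i\}$. The $q_i$ are pairwise orthogonal, and $(1-q_i)y_i(1-q_i)=0$ by (\ref{eq:good}). Hence $y_i=q_iy_i+(1-q_i)y_iq_i$, and
$$\Bigl\|\sum_iy_i\Bigr\|\leqslant\Bigl\|\sum_iq_iy_i\Bigr\|+\Bigl\|\sum_iq_iy_i^*(1-q_i)\Bigr\|\leqslant2\sqrt n\,\|y\|.$$
Each $\lambda(h_i)$ commutes with $p_K$. So the average of the $\lambda(h_i)x\lambda(h_i)^*$ is within $2\|y\|/\sqrt n$ of $\omega_K(x)p_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Lemma~\ref{lem:good} we can let $K$ run through a decreasing sequence of good subgroups with trivial intersection. The projections $p_K$ then form an approximate unit of $C^*_r(G)$.

Let $I$ be a nonzero closed two-sided ideal, and let $x\in I$ be positive and nonzero. For all small $K$ we have $p_Kxp_K\neq0$, and so $\omega_K(p_Kxp_K)>0$. The $\lambda(h)$ are multipliers of $C^*_r(G)$, so Lemma~\ref{lem:powers} gives $p_K\in I$. Hence $I=C^*_r(G)$.

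Now let $G$ be unimodular and non-discrete. The Plancherel weight $\lambda(f)\mapsto f(1)$ is then a trace, and it restricts to $\omega_K/\mu(K)$ on $A_K$. For $h\in N_G(K)$ the element $\lambda(h)p_K$ is a unitary of $A_K$. So by Lemma~\ref{lem:powers}, $\omega_K$ is the only tracial state on $A_K$. A densely defined lower semicontinuous trace $\phi$ on $C^*_r(G)$ is finite on projections, and $\phi(x)=\lim\phi(p_Kxp_K)$ for $x\geqslant0$. As the $A_K$ are nested, $\phi$ is a multiple of the Plancherel weight.

Let $e$ be a central projection of $L(G)$. Then $x\mapsto\omega_K(ex)$ is a trace on $A_K$, so it is a multiple of $\omega_K$. Since $\omega_K$ is normal and faithful, $ep_K$ is $0$ or $p_K$. As $p_K$ increases to $1$, we get $e\in\{0,1\}$, and $L(G)$ is a factor. Its corner $p_KL(G)p_K$ has a faithful tracial state, and it is infinite-dimensional because $G$ is not compact. The trace of $p_K$ is $1/\mu(K)$, which tends to infinity. So $L(G)$ has type $\mathrm{II}_\infty$.
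\end{proof}

For $\beta\in X_\pi$, Proposition~\ref{prn:normal}, (A1), (A5) and Lemma~\ref{lem:IA} show that $G_\beta$ satisfies all the hypotheses of Theorem~\ref{thm:criterion}, with $V=B$. This gives part (2) of Theorem~\ref{thm:main}. Parts (3) and (4) then follow from Theorem~\ref{thm:simple}.

\begin{thebibliography}{99}

\bibitem{Abe} M.~Ab\'ert, Group laws and free subgroups in topological groups, \emph{Bull. London Math. Soc.} 37 (2005), 525--534.

\bibitem{BELRVW} Y.~Barnea, M.~Ershov, A.~Le Boudec, C.~D.~Reid, M.~Vannacci and T.~Weigel, On commensurators of free groups and free pro-$p$ groups, arXiv:2507.04120.

\bibitem{BEW} Y.~Barnea, M.~Ershov and T.~Weigel, Abstract commensurators of profinite groups, \emph{Trans. Amer. Math. Soc.} 363 (2011), 5381--5417.

\bibitem{BKKO} E.~Breuillard, M.~Kalantar, M.~Kennedy and N.~Ozawa, $C^*$-simplicity and the unique trace property for discrete groups, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 126 (2017), 35--71.

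\bibitem{CLM} P.-E.~Caprace, A.~Le Boudec and N.~Matte Bon, Piecewise strongly proximal actions, free boundaries and the Neretin groups, \emph{Bull. Soc. Math. France} 150 (2022), 773--795.

\bibitem{CM} P.-E.~Caprace and N.~Monod, Future directions in locally compact groups: a tentative problem list, in \emph{New directions in locally compact groups}, London Math. Soc. Lecture Note Ser. 447, Cambridge University Press, 2018.

\bibitem{CRW14} P.-E.~Caprace, C.~D.~Reid and G.~A.~Willis, Limits of contraction groups and the Tits core, \emph{J. Lie Theory} 24 (2014), 957--967.

\bibitem{CRW17} P.-E.~Caprace, C.~D.~Reid and G.~A.~Willis, Locally normal subgroups of totally disconnected groups. Part II: Compactly generated simple groups, \emph{Forum Math. Sigma} 5 (2017), e12.

\bibitem{Cas} I.~Castellano, J.~Fari\~na-Asategui, M.~E.~Garciarena, B.~Marchionna, M.~Quick, C.~D.~Reid, S.~M.~Smith, S.~Tornier, M.~Vannacci and J.~S.~Wilson, Uncountably many local isomorphism types of compactly generated simple groups, arXiv:2609.17410.

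\bibitem{Dix} J.~D.~Dixon, Most finitely generated permutation groups are free, \emph{Bull. London Math. Soc.} 22 (1990), 222--226.

\bibitem{GIMP} M.~Giudici, A.~A.~Ivanov, L.~Morgan and C.~E.~Praeger, A characterisation of weakly locally projective amalgams related to $A_{16}$ and the sporadic simple groups $M_{24}$ and $He$, arXiv preprint, 2014.

\bibitem{Gol} D.~M.~Goldschmidt, Automorphisms of trivalent graphs, \emph{Ann. of Math.} 111 (1980), 377--406.

\bibitem{dlH} P.~de la Harpe, On simplicity of reduced $C^*$-algebras of groups, \emph{Bull. London Math. Soc.} 39 (2007), 1--26.

\bibitem{KK} M.~Kalantar and M.~Kennedy, Boundaries of reduced $C^*$-algebras of discrete groups, \emph{J. Reine Angew. Math.} 727 (2017), 247--267.

\bibitem{Koch} H.~Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.

\bibitem{Mor} B.~Morando, The regular representation of Neretin groups is factorial, arXiv preprint, 2025.

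\bibitem{Muk} M.~Mukohara, $C^*$-simplicity of relative profinite completions of generalized Baumslag--Solitar groups, arXiv preprint.

\bibitem{Pow} R.~T.~Powers, Simplicity of the $C^*$-algebra associated with the free group on two generators, \emph{Duke Math. J.} 42 (1975), 151--156.

\bibitem{Raum} S.~Raum, $C^*$-simplicity of locally compact Powers groups, \emph{J. Reine Angew. Math.} 748 (2019), 173--205; erratum, 772 (2021).

\bibitem{RZ} L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, second edition, Springer, 2010.

\bibitem{Ser} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{Smi} S.~M.~Smith, A product for permutation groups and topological groups, \emph{Duke Math. J.} 166 (2017), 2965--2999.

\bibitem{Suz17} Y.~Suzuki, Elementary constructions of non-discrete $C^*$-simple groups, \emph{Proc. Amer. Math. Soc.} 145 (2017), 1369--1371.

\bibitem{Suz22} Y.~Suzuki, $C^*$-simplicity has no local obstruction, \emph{Forum Math. Sigma} 10 (2022), e18.

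\end{thebibliography}

\end{document}
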